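\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks[4]

\let\pa=\partial
\let\f=\frac
\let\e=\varepsilon
\def\eqdef{\buildrel\hbox{\footnotesize def}\over =}
\def\dive{\mathop{\rm div}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\newcommand{\vv}[1]{\boldsymbol{#1}}
\newcommand{\andf}{\quad\hbox{and}\quad}
\newcommand{\with}{\quad\hbox{with}\quad}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Non-uniqueness for 2-D Navier-Stokes equations]
{On the non-uniqueness of solutions to 2-D Navier-Stokes equations with large Fourier mode data}
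\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In this paper, we show that the unforced 2-D incompressible Navier-Stokes equations have infinitely many global solutions, smooth for positive time, with the circular initial velocity $a\,r^{-1}\cos(N\log r)\,\vv e_\theta$, when $N$ and then $a$ are large. All of them obey the scale-invariant bounds of the heat flow, and any two differ by a field of finite energy. Hence the classical uniqueness theorem in $L^2(\R^2)$ does not extend to $L^{2,\infty}(\R^2)$. The main idea is that the linearized Euler operator of a flow carried by one large Fourier mode is governed by a zero mode which does not depend on the phase. This yields a spectral gap at all times, along which an instability passes from arbitrarily small scales to the unit scale. The same method gives non-unique Leray-Hopf solutions, without force, for the 2-D equations with dissipation $(-\Delta)^{\beta/2}$ in the whole range $0<\beta<2$.
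\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the uniqueness of solutions to the two-dimensional incompressible Navier-Stokes equations without external force:
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\pa_t u+u\cdot\nabla u-\Delta u+\nabla P=0,\qquad (t,x)\in\R^+\times\R^2,\\
&\dive u=0,\\
&u|_{t=0}=u_{\rm in}.
\end{aligned}
\right.
\end{equation}
The unknowns are the velocity $u$ and the pressure $P$.

By the works of Leray \cite{Le}, Ladyzhenskaya \cite{La}, and Lions and Prodi \cite{LP}, each $u_{\rm in}\in L^2$ generates exactly one solution of finite energy, and two such solutions satisfy
\begin{equation}\label{stab}
\|u_1(t)-u_2(t)\|_{L^2}\leq \|u_1(0)-u_2(0)\|_{L^2}\exp\bigl(C\|u_1(0)\|_{L^2}^2\bigr).
\end{equation}
Well-posedness for large data has since been extended to much bigger scale-invariant spaces: to critical Besov spaces with finite indices by Gallagher and Planchon \cite{GP}, to the closure of the Schwartz class in $BMO^{-1}$ by Germain \cite{Ge}, and to data whose vorticity is a finite measure by Gallagher and Gallay \cite{GG}.

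These results leave out the data which merely satisfy $|u_{\rm in}(x)|\leq C|x|^{-1}$, and more generally the Lorentz space $L^{2,\infty}$. Such data miss $L^2$ only by a logarithm. Small ones are covered by Koch and Tataru \cite{KT}. The question which we address is whether uniqueness persists for large ones.

\smallskip

In three dimensions, Jia and \v Sver\'ak \cite{JS14,JS15} predicted that it does not, the cause being an instability in similarity variables; see \cite{GS,IJP} for numerical evidence. Using the unstable vortices of Vishik \cite{Vi}, Albritton, Bru\'e and Colombo \cite{ABC} realized this scenario with an external force. Without force, non-unique Leray-Hopf solutions in $\R^3$ were obtained with computer assistance by Hou, Wang and Yang \cite{HWY}, and recently through a cascade construction by Hou, Qin, Song and Zhang \cite{HQSZ}.

In the plane, Albritton, Guillod, Korobkov and Ren \cite{AGKR} constructed self-similar solutions for large $(-1)$-homogeneous data and found numerically that they are not unique. Cheskidov and Luo \cite{CL} produced by convex integration non-unique weak solutions in $C_tL^p$, $p<2$, on the torus, which is a supercritical class. The inverse cascade constructions of Coiculescu and Palasek \cite{CP} and of Cheskidov, Dai and Palasek \cite{CDP} reach critical spaces of negative regularity, such as $BMO^{-1}$. To the best of our knowledge, non-uniqueness for \eqref{NS} has not been proved for data bounded by $C|x|^{-1}$ and solutions bounded in $L^{2,\infty}$.

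\smallskip

The force in \cite{Vi,ABC} allows one to choose an unstable profile and to multiply it by a large constant. Without force, circular flows can still be multiplied by any constant, since they solve the heat equation. But the only self-similar one is the Oseen vortex, which is unique by \cite{GG}. We refer to Binz and Coiculescu \cite{BC} for a study of this obstruction.

Our way around it comes from the paper \cite{LZ} by Liu and Zhang. They considered 3-D data made of a single large Fourier mode $N$ in the angular variable $\theta$. They showed that the solution stays concentrated on this frequency, which is damped at the scale-invariant rate $N^2/r^2$, and they treated the zero mode separately from the harmonics $kN$, $k\neq 0$. The outcome there is global regularity. Here we place the large mode in the variable $\log r$, which is conjugate to $\theta$, and the outcome is instability.

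Let $(r,\theta)$ be the polar coordinates, $\vv e_r\eqdef(\cos\theta,\sin\theta)$ and $\vv e_\theta\eqdef(-\sin\theta,\cos\theta)$. By a {\it cut-off} we mean a function $\chi\in C_c^\infty([0,\infty[)$ which equals $1$ near $0$. We first prove the following theorem.

\begin{thm}\label{thm1}
{\sl There exists $N_0$ such that for every $N\geq N_0$ and every $\kappa>1$ there exists $a_0$ with the following property. Let $a\geq a_0$, and let $\chi$ be a cut-off or $\chi\equiv1$. Then the system \eqref{NS} with
\begin{equation}\label{data}
u_{\rm in}(x)=a\,\chi(r)\,\f{\cos(N\log r)}{r}\,\vv e_\theta
\end{equation}
has a continuum of distinct global mild solutions, smooth for $t>0$. Each has the form $u=e^{t\Delta}u_{\rm in}+v$, where for every integer $k\geq0$,
\begin{equation}\label{vest}
v\in C(]0,\infty[;H^k)\andf \|v(t)\|_{H^k}\leq C_k\,t^{\kappa-\f k2}\quad\hbox{for }0<t\leq1.
\end{equation}
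In particular, $u(t)\to u_{\rm in}$ in $L^p_{\rm loc}$ for $1\leq p<2$, and for every finite $T$,
\begin{equation}\label{crit}
\sup_{0<t\leq T}\Bigl(\|u(t)\|_{L^{2,\infty}}+\sqrt t\,\|u(t)\|_{L^\infty}\Bigr)<\infty.
\end{equation}}
\end{thm}

\begin{rmk}
\begin{enumerate}
\item[(1)] One of the solutions is the circular flow $e^{t\Delta}u_{\rm in}$. The others break the rotational symmetry of the datum.
\item[(2)] For $\chi\equiv1$, the datum \eqref{data} is discretely self-similar with factor $e^{2\pi/N}$, which can be as close to $1$ as we wish. For a cut-off, it is compactly supported, smooth outside the origin, and belongs to $L^p$ for all $p<2$.
\item[(3)] We do not settle the case of exactly homogeneous data, which is the one computed in \cite{AGKR}.
\end{enumerate}
\end{rmk}

Theorem \ref{thm1} also has a consequence for smooth solutions of finite energy: the exponential factor in \eqref{stab} is optimal.

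\begin{cor}\label{cor1}
{\sl There exist $c,\delta,t_0>0$ such that for every large $E$, the system \eqref{NS} has two smooth solutions $u_1,u_2$ with
$$\|u_1(0)\|_{L^2}+\|u_2(0)\|_{L^2}\leq E,\quad \|u_1(0)-u_2(0)\|_{L^2}\leq e^{-cE^2},\quad \|u_1(t_0)-u_2(t_0)\|_{L^2}\geq\delta.$$}
\end{cor}

Our second theorem concerns the system
\begin{equation}\label{NSb}
\pa_t u+u\cdot\nabla u+\Lambda^\beta u+\nabla P=0,\qquad \dive u=0,\qquad u|_{t=0}=u_{\rm in},
\end{equation}
in $\R^+\times\R^2$, where $\Lambda^\beta\eqdef(-\Delta)^{\beta/2}$. Recall that a Leray-Hopf solution is a weak solution in $L^\infty_tL^2\cap L^2_t\dot H^{\beta/2}$ which satisfies the energy inequality. It is unique when $\beta\geq2$. For $0<\beta<2$, Albritton and Colombo \cite{AC} proved non-uniqueness with a singular force. Without force, convex integration gives non-uniqueness on the three-dimensional torus for $\beta<\f25$ (Colombo, De Lellis and De Rosa \cite{CDD}) and for $\beta<\f23$ (De Rosa \cite{DR}). We remove the force in the whole range of \cite{AC}.

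\begin{thm}\label{thm2}
{\sl Let $0<\beta<2$. There exists $N_0$ such that for every $N\geq N_0$, every sufficiently large $a$ and every cut-off $\chi$, the system \eqref{NSb} with
\begin{equation}\label{datab}
u_{\rm in}(x)=a\,\chi(r)\,r^{1-\beta}\cos(N\log r)\,\vv e_\theta
\end{equation}
has a continuum of distinct global Leray-Hopf solutions. They belong to $C([0,\infty[;L^2)$, are smooth for $t>0$, and satisfy
\begin{equation}\label{eneq}
\|u(t)\|_{L^2}^2+2\int_s^t\|\Lambda^{\f\beta2}u(t')\|_{L^2}^2\,dt'=\|u(s)\|_{L^2}^2,\qquad 0\leq s\leq t.
\end{equation}}
\end{thm}

\begin{rmk}
\begin{enumerate}
\item[(1)] Thus $\beta=2$ is the exact threshold for the uniqueness of Leray-Hopf solutions of the unforced equations in the plane.
\item[(2)] The vorticity of \eqref{datab} belongs to $L^p$ for $1\leq p<2/\beta$. After a rescaling of time, Theorem \ref{thm2} says that the single datum with $a=1$ has infinitely many Leray-Hopf solutions for every sufficiently small viscosity.
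\item[(3)] Regarded as independent of $x_3$, these solutions give the same conclusion for the 3-D system on $\R^2\times\mathbb T$, for every $0<\beta<2$.
\end{enumerate}
\end{rmk}

\noindent{\bf Notations:} We write $x^\perp\eqdef(-x_2,x_1)=r\vv e_\theta$, $\nabla^\perp\eqdef(-\pa_2,\pa_1)$ and $v=v^r\vv e_r+v^\theta\vv e_\theta$. The Hilbert space of complex divergence-free fields in $L^2(\R^2)$ is denoted by $X$, its norm by $\|\cdot\|$, and the orthogonal projection onto it by $\PP$. We set $H^\infty\eqdef\bigcap_kH^k$. The space of continuous functions vanishing at infinity is $C_0$, and ${\rm spr}$ is the spectral radius. The letter $C$ stands for constants which may depend on the parameters already fixed.

\section{Ideas and structure of the proof}\label{secidea}

We treat the two theorems together. From now on $0<\beta\leq2$, the datum is given by \eqref{datab}, and $\chi$ is a cut-off, or possibly $\chi\equiv1$ when $\beta=2$.

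Let $G_t$ be the kernel of $e^{-t\Lambda^\beta}$ in $\R^4$. Identifying functions of $r$ with radial functions on $\R^4$, we set
\begin{equation}\label{defOm}
\Omega(t)\eqdef G_t*\bigl(r^{-\beta}\cos(N\log r)\bigr)\andf
\Omega_\chi(t)\eqdef G_t*\bigl(\chi(r) r^{-\beta}\cos(N\log r)\bigr).
\end{equation}
By Bochner's relation \cite[Chapter IV]{SW}, a radial Fourier multiplier acts on $f(r)x^\perp$ in $\R^2$ as it acts on $f(r)$ in $\R^4$. Hence
$$\bar u(t)\eqdef e^{-t\Lambda^\beta}u_{\rm in}=a\,\Omega_\chi(t,r)\,x^\perp.$$
Since $\bar u\cdot\nabla\bar u=-a^2\Omega_\chi^2\,x$ is a gradient, $\bar u$ solves \eqref{NSb}. The function $\Omega$ is discretely self-similar:
\begin{equation}\label{DSS}
\ell\,\Omega(\ell t,\mu r)=\Omega(t,r)\with \mu\eqdef e^{2\pi/N}\andf \ell\eqdef\mu^\beta.
\end{equation}

The first part of the next lemma says that $\Omega$ stays on the frequency $N$ and is damped at the rate $(N/r)^\beta$. The proof is given in Appendix \ref{appA}.

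\begin{lem}\label{lemOm}
{\sl {\rm(i)} For $\sigma\in\R$, let
$$W_{N,t}(\sigma)\eqdef N^\beta t\,\Omega\bigl(t,Nt^{\f1\beta}e^\sigma\bigr),\quad
A(\sigma)\eqdef e^{-\beta\sigma}\exp\bigl(-e^{-\beta\sigma}\bigr),\quad \phi_{N,t}\eqdef N\log\bigl(Nt^{\f1\beta}\bigr).$$
Then
\begin{equation}\label{profile}
\lim_{N\to\infty}\ \sup_{t>0,\ \sigma\in\R}\bigl|W_{N,t}(\sigma)-A(\sigma)\cos(N\sigma+\phi_{N,t})\bigr|=0.
\end{equation}

\noindent{\rm(ii)} For fixed $N$ and $t>0$, $\Omega(t)$ is smooth. The functions $\Omega(t)$ and $r\pa_r\Omega(t)$ belong to $C_0(\R^4)$ and depend continuously on $t$ in this space.

\noindent{\rm(iii)} For fixed $N$, $a$, $\chi$, and all $t>0$, the field $\bar u(t)$ is bounded and
\begin{gather}
\|\Omega_\chi(t)-\Omega(t)\|_{L^\infty}+\|r\pa_r(\Omega_\chi-\Omega)(t)\|_{L^\infty}\leq C,\label{trunc}\\
\|\nabla^j\bar u(t)\|_{L^\infty}\leq C_j\,t^{-1-\f{j-1}\beta},\qquad j\geq1.\label{derubar}
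\end{gather}}
\end{lem}

We look for other solutions in the form $u=\bar u+v$, so that
\begin{equation}\label{eqv}
\pa_tv+\Lambda^\beta v+\PP\bigl(\bar u\cdot\nabla v+v\cdot\nabla\bar u+v\cdot\nabla v\bigr)=0.
\end{equation}
For small times, this equation will be compared with the linear equation
\begin{equation}\label{lin}
\pa_tv+\Lambda^\beta v+a\,\PP\bigl(\Omega x^\perp\cdot\nabla v+v\cdot\nabla(\Omega x^\perp)\bigr)=0.
\end{equation}

We decompose $X$ into the orthogonal sum of the spaces $X_m$, $m\in\Z$, where $X_m$ consists of the fields for which $e^{-im\theta}(v^r,v^\theta)$ depends only on $r$. One has
\begin{equation}\label{ident}
v\cdot\nabla(\Omega x^\perp)=\Omega v^\perp+r\pa_r\Omega\,v^r\vv e_\theta,\andf
x^\perp\cdot\nabla v=imv+v^\perp\ \hbox{ for }v\in X_m.
\end{equation}
So on $X_m$, the equation \eqref{lin} reads
\begin{equation}\label{linm}
\pa_tv+\Lambda^\beta v=\f at\,\cB_m(t)v\with \cB_m(t)\eqdef\cJ_m(t)+\cK_m(t),
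\end{equation}
where
$$\cJ_m(t)v\eqdef-t\,\PP\bigl(im\Omega v+2\Omega v^\perp\bigr)\andf
\cK_m(t)v\eqdef-t\,\PP\bigl(r\pa_r\Omega\,v^r\vv e_\theta\bigr).$$
These operators do not depend on $a$. They are bounded on $X_m$ and norm continuous in $t$. The operator $\cJ_m(t)$ is skew-adjoint, and by \eqref{DSS} the norm of $\cK_m(t)$ is bounded uniformly in $m$ and $t$.

Solving \eqref{linm} by Duhamel's formula and summing over $m$, we obtain the propagator $S(t,s)$ of \eqref{lin} on $X$, for $0<s\leq t$. It satisfies $\|S(t,s)\|\leq(t/s)^{Ca}$, and $v(t)=S(t,s)v(s)$ obeys
\begin{equation}\label{energy}
\|v(t)\|^2+2\int_s^t\|\Lambda^{\f\beta2}v\|^2\,dt'=\|v(s)\|^2-2a\Re\int_s^t\!\!\int_{\R^2}r\pa_r\Omega\ v^r\,\overline{v^\theta}\,dx\,dt'.
\end{equation}
Every weak solution of \eqref{lin} which is weakly continuous with values in $X$ is given by $S$, because its projection on each $X_m$ solves \eqref{linm}. Real $H^\infty$ solutions of \eqref{eqv} also satisfy \eqref{energy}, with $\Omega_\chi$ in place of $\Omega$.

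Let $\cD$ be the unitary dilation $(\cD v)(x)\eqdef\mu\,v(\mu x)$. By \eqref{DSS},
\begin{equation}\label{conj}
\cB_m(\ell t)=\cD^{-1}\cB_m(t)\cD\andf S(\ell t,\ell s)=\cD^{-1}S(t,s)\cD.
\end{equation}
Consequently the monodromy operator $\cM\eqdef\cD\,S(\ell,1)$ satisfies
\begin{equation}\label{power}
\cM^k=\cD^kS(\ell^k,1),\qquad k\geq1.
\end{equation}

The proof has three steps. The first one, in Section \ref{secgap}, is where the large Fourier mode is used.

\begin{prop}\label{propgap}
{\sl There exist an integer $m\geq2$ and a number $N_0$, depending only on $\beta$, with the following property. For each $N\geq N_0$ there is $\gamma>0$ such that, for every $t>0$,
\begin{enumerate}
\item[(i)] $\cB_m(t)$ has no spectrum on the line $\Re\lambda=\gamma$;
\item[(ii)] its spectrum in $\{\Re\lambda>\gamma\}$ is a nonempty finite set of eigenvalues of finite algebraic multiplicity.
\end{enumerate}}
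\end{prop}

Instability of each frozen profile would not be enough for us, since every unstable ring of the flow is eventually erased by the dissipation. What matters is that one line separates the spectrum at all times. For large $a$, a solution can then follow the unstable subspace as it moves outwards with the scale $r\sim Nt^{1/\beta}$. This is the second step, proved in Section \ref{secgrowth}.

\begin{prop}\label{propgrowth}
{\sl Let $N\geq N_0$ and $\gamma$ be as in Proposition \ref{propgap}. Then ${\rm spr}(\cM)\geq\ell^{a\gamma}$ for all sufficiently large $a$.}
\end{prop}

The third step follows the principle of Jia and \v Sver\'ak \cite{JS15} that growth in $\log t$ produces a solution emerging from zero. It is carried out in Section \ref{secnonlin}.

\begin{prop}\label{propnonlin}
{\sl Let $\kappa>2/\beta$ and assume that ${\rm spr}(\cM)>\ell^\kappa$. Then \eqref{eqv} has a continuum of distinct real solutions $v$ such that, for every integer $k\geq0$,
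\begin{equation}\label{vestb}
v\in C(]0,\infty[;H^k)\andf\|v(t)\|_{H^k}\leq C_k\,t^{\kappa-\f k\beta}\quad\hbox{for }0<t\leq1.
\end{equation}}
\end{prop}

Granting these propositions, we can prove our first theorem.

\begin{proof}[{\bf Proof of Theorem \ref{thm1}}]
Let $\beta=2$ and $N\geq N_0$. We choose $a_0>\kappa/\gamma$ so large that Proposition \ref{propgrowth} holds for $a\geq a_0$. Proposition \ref{propnonlin} then provides a continuum of smooth solutions $u=\bar u+v$ which satisfy \eqref{vest}. Since $|u_{\rm in}|\leq a/r$, the heat flow $\bar u$ satisfies \eqref{crit} and converges to $u_{\rm in}$ in $L^p_{\rm loc}$ for $p<2$. By \eqref{vest}, the same is true of $u$.

It remains to check that $u$ is a mild solution. Duhamel's formula holds between any two times $0<s<t$. As $s\to0$, we have
$$e^{(t-s)\Delta}u(s)=\bar u(t)+e^{(t-s)\Delta}v(s)\to\bar u(t).$$
The integral term converges in $L^2$, because \eqref{crit} gives $\|(u\otimes u)(t')\|_{L^2}\leq C(t')^{-1/2}$.
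\end{proof}

Theorem \ref{thm2} and Corollary \ref{cor1} will be deduced in Section \ref{secthm2}.

\section{The spectrum of the operator $\cB_m(t)$}\label{secgap}

In this section we prove Proposition \ref{propgap}. We take $m\geq2$ and use the variable $\sigma$ defined by $r=Nt^{1/\beta}e^\sigma$. A dot denotes $\pa_\sigma$.

For $\Re c>0$, the function $D\eqdef1+iW_{N,t}/c$ satisfies $|D|\geq\Re c/|c|>0$. We introduce
$$\cT_{N,t}(c)\eqdef\pa_\sigma-\begin{pmatrix}1&D^{-2}\\ (m^2-1)D^2&-1\end{pmatrix},$$
which we regard as a bounded operator from $H^{\f12}(\R)^2$ to $H^{-\f12}(\R)^2$. No derivative of $W_{N,t}$ appears in it.

\begin{lem}\label{lemred}
{\sl The spectrum of $\cB_m(t)$ in $\{\Re\lambda>0\}$ consists of isolated eigenvalues of finite algebraic multiplicity. For $\Re c>0$, the number $\lambda=mN^{-\beta}c$ is an eigenvalue if and only if $\cT_{N,t}(c)$ is not injective.}
\end{lem}

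\begin{proof}
The elements of $X_m$ are the fields $v=\nabla^\perp(\psi e^{im\theta})$ with $\psi\in H^1(\R,d\sigma)$. For such a field,
$$v^r=-\f{im}r\,\psi\, e^{im\theta}\andf\|v\|^2=2\pi\int_\R\bigl(|\dot\psi|^2+m^2|\psi|^2\bigr)\,d\sigma.$$
Hence $\|r\pa_r\Omega\,v^r\|_{L^2}^2=2\pi m^2\int|\dot\Omega\psi|^2\,d\sigma$. By Lemma \ref{lemOm} (ii), $\dot\Omega=r\pa_r\Omega$ tends to zero as $\sigma\to\pm\infty$. So $\cK_m(t)$ is compact by Rellich's theorem. Since $\cJ_m(t)$ is skew-adjoint, the first assertion follows from the analytic Fredholm theorem.

Testing against $\nabla^\perp(\varphi e^{im\theta})$ with $\varphi\in C_c^\infty(\R)$, we see that $\cB_m(t)v=\lambda v$ is equivalent to the corresponding vorticity equation in $\{r>0\}$. The vorticity of $\Omega x^\perp$ is $2\Omega+\dot\Omega$, so this is Rayleigh's equation
$$(\lambda+imt\Omega)(\ddot\psi-m^2\psi)=imt\,(\ddot\Omega+2\dot\Omega)\,\psi.$$
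As $\lambda+imt\Omega=\lambda D$, it can be written
$$D(\ddot\psi-m^2\psi)=(\ddot D+2\dot D)\psi.$$
We use the substitution of Howard \cite{Ho}, $\psi=Dh$, and we set $g\eqdef D^2(\dot h-h)$. The equation becomes $D^2\ddot h+2D\dot D(\dot h-h)=m^2D^2h$, that is,
\begin{equation}\label{sys}
\dot h=h+D^{-2}g\andf\dot g=(m^2-1)D^2h-g.
\end{equation}
For fixed $N$, the functions $D$, $D^{-1}$ and $\dot D$ are bounded. So if $\psi\in H^1$, then $(h,g)\in L^2$, and \eqref{sys} gives $(h,g)\in H^1$. Conversely, a nonzero solution of \eqref{sys} in $H^{\f12}$ belongs to $H^1$ and has $h\neq0$. Then $\psi=Dh$ defines an eigenvector.
\end{proof}

By \eqref{profile}, the coefficients $D^{\pm2}$ are asymptotically sums of harmonics $e^{ikN\sigma}$ with slowly varying amplitudes. Their zero modes are
$$q_\pm(\sigma,c)\eqdef\f1{2\pi}\int_0^{2\pi}\Bigl(1+\f{iA(\sigma)\cos y}c\Bigr)^{\pm2}dy,$$
and we set
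$$\cT(c)\eqdef\pa_\sigma-\begin{pmatrix}1&q_-\\ (m^2-1)q_+&-1\end{pmatrix}.$$
This operator depends neither on $N$ nor on $t$. The next lemma shows that the other harmonics are negligible.

\begin{lem}\label{lemav}
{\sl {\rm(i)} The families $\cT_{N,t}(c)$ and $\cT(c)$ are holomorphic in $\{\Re c>0\}$ and consist of Fredholm operators of index zero. There exists $R$, depending only on $m$, such that they are invertible for $|c|\geq R$, all $t>0$ and all large $N$.

\noindent{\rm(ii)} As $N\to\infty$, $\cT_{N,t}(c)\to\cT(c)$ in operator norm, uniformly for $t>0$ and for $c$ in compact subsets of $\{\Re c>0\}$.}
\end{lem}

\begin{proof}
(i) Let $\cT_0$ be the operator obtained for $D=1$. Its matrix has the eigenvalues $\pm m$, so the Fourier transform shows that $\cT_0$ is an isomorphism from $H^{\f12}$ onto $H^{-\f12}$. Multiplication by a bounded function $b$ maps $H^{\f12}$ to $H^{-\f12}$ with norm at most $\|b\|_{L^\infty}$, and it is compact if $b$ vanishes at infinity. Since $A$ vanishes at infinity, $\cT(c)-\cT_0$ is compact.

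The function $D$ has nonzero limits at $\pm\infty$. We choose a smooth, nowhere vanishing function $D_*$ which equals these limits outside a compact set. Then
$${\rm diag}(1,D_*^{-2})\,\cT_{N,t}(c)\,{\rm diag}(1,D_*^2)-\cT_0$$
is multiplication by a matrix which vanishes at infinity, hence is compact. So both families are Fredholm of index zero, and they are clearly holomorphic. Finally, $\|A\|_{L^\infty}=e^{-1}$, and \eqref{profile} gives $\|W_{N,t}\|_{L^\infty}\leq1$ for large $N$. Thus both operators differ from $\cT_0$ by $O(m^2/|c|)$ for $|c|\geq2$, and a Neumann series gives $R$.

(ii) For $c$ in a compact subset of $\{\Re c>0\}$ and $w\in[-1,1]$, the functions $(1+iw/c)^{\pm2}$ are uniformly Lipschitz in $(w,c)$. It is therefore enough to treat a fixed $c$, and by \eqref{profile} we may replace $W_{N,t}$ with $A\cos(N\sigma+\phi_{N,t})$. The entries of $\cT_{N,t}(c)-\cT(c)$ then have the form $b(\sigma,N\sigma+\phi_{N,t})$. Here $b(\sigma,y)$ is continuous, $2\pi$-periodic with zero mean in $y$, and tends to zero uniformly as $|\sigma|\to\infty$.

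Such a function $b$ is a uniform limit of finite sums
$$\sum_{k\neq0}b_k(\sigma)e^{iky}\with b_k\in C_c^\infty(\R).$$
Multiplication by $b_k$ is bounded on $H^{\f12}$. Multiplication by $e^{ik(N\sigma+\phi_{N,t})}$ maps $H^{\f12}$ to $H^{-\f12}$ with norm
$$\sup_{\eta\in\R}\,(1+\eta^2)^{-\f14}\bigl(1+(\eta+kN)^2\bigr)^{-\f14}\leq C|kN|^{-\f12}.$$
This proves the convergence, uniformly in $t$.
\end{proof}

The zero mode is unstable. This is a circular and inviscid version of the long-wave instability of sinusoidal shear flows, found by Meshalkin and Sinai \cite{MS}.

\begin{lem}\label{leminst}
{\sl If $m$ is large enough, there exists $c_0>0$ such that $\cT(c_0)$ is not injective.}
\end{lem}

\begin{proof}
Let $c>0$. Differentiating the identity
$$\f1{2\pi}\int_0^{2\pi}\f{dy}{c+iA\cos y}=(c^2+A^2)^{-\f12}$$
with respect to $c$ gives $q_-$, while $q_+$ is computed directly:
$$q_-=\Bigl(1+\f{A^2}{c^2}\Bigr)^{-\f32}\andf q_+=1-\f{A^2}{2c^2}.$$
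For real $h\in H^1(\R)$, we consider
$$Q_c(h)\eqdef\int_\R\Bigl(q_-^{-1}(\dot h-h)^2+(m^2-1)\,q_+h^2\Bigr)\,d\sigma\andf
I(c)\eqdef\inf_{\|h\|_{H^1}=1}Q_c(h).$$
Notice that $q_-^{-1}\geq1$ and $\int(\dot h-h)^2\,d\sigma=\|h\|_{H^1}^2$. The function $I$ is continuous on $]0,\infty[$. For $c=1$ we have $q_+\geq0$, so $I(1)\geq1$. For $c=\f15$ we have $q_+(0)=1-\f{25}{2e^2}<0$. We fix $h_0\neq0$ supported in the set where $q_+(\cdot,\f15)<0$, and take $m$ so large that $Q_{1/5}(h_0)<0$. Then $I(c_0)=0$ for some $c_0\in\,]\f15,1[$.

Let $h_n\rightharpoonup h$ in $H^1$ be a minimizing sequence for $I(c_0)$. The only negative term of $Q_{c_0}$ is a multiple of $\int A^2h^2\,d\sigma$, which is weakly continuous. Hence $Q_{c_0}(h)\leq0$. Moreover $h\neq0$, for otherwise $\liminf Q_{c_0}(h_n)\geq1$. So $h$ is a zero of the nonnegative form $Q_{c_0}$, and it solves the Euler-Lagrange equation
$$-\dot g-g+(m^2-1)\,q_+h=0\with g\eqdef q_-^{-1}(\dot h-h).$$
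This shows that $(h,g)\in H^1$ and $\cT(c_0)(h,g)=0$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{propgap}}]
We fix $m$ and $c_0$ as in Lemma \ref{leminst}. Let $\Sigma$ be the set of points of $\{\Re c>0\}$ where $\cT(c)$ is not invertible. By Lemma \ref{lemav} (i) and the analytic Fredholm theorem, $\Sigma$ is discrete in this half-plane and contained in $\{|c|<R\}$. So we can choose $\gamma_0\in\,]c_0/2,c_0[$ such that the line $\Re c=\gamma_0$ does not meet $\Sigma$. We also choose a closed disc $\Delta_0\subset\{\Re c>\gamma_0\}$, centered at $c_0$, whose boundary does not meet $\Sigma$.

By Lemma \ref{lemav}, for large $N$ and all $t>0$, the operator $\cT_{N,t}(c)$ is invertible on the whole line $\Re c=\gamma_0$. It is also invertible on $\pa\Delta_0$, with $\|\cT_{N,t}(c)^{-1}\|\leq C_1$ for a constant $C_1$ independent of $N$ and $t$. We take $N_0$ so large that, in addition,
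$$\|\cT_{N,t}(c_0)-\cT(c_0)\|<C_1^{-1}\quad\hbox{for all }N\geq N_0,\ t>0.$$

Suppose that, for some $N\geq N_0$ and $t>0$, $\cT_{N,t}(c)$ is injective for all $c\in\Delta_0$. Having index zero, it is invertible there. The maximum principle gives $\|\cT_{N,t}(c_0)^{-1}\|\leq C_1$. Then $\cT(c_0)$ is invertible, which is false. Thus $\cT_{N,t}(c)$ has a kernel for some $c\in\Delta_0$. By Lemma \ref{lemred}, the proposition holds with $\gamma=mN^{-\beta}\gamma_0$.
\end{proof}

\section{The proof of Proposition \ref{propgrowth}}\label{secgrowth}

For ordinary differential equations, a uniform spectral gap of slowly varying coefficients yields an exponential dichotomy; see Coppel \cite{Co}. In \eqref{linm} the dissipation is an additional singular perturbation. We handle it by an invariant cone argument which uses only weak convergence and the energy inequality. The same argument will serve again in Section \ref{secnonlin}.

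For a bounded projection $\Pi$ on a Hilbert space, we set
$$\cC(\Pi)\eqdef\bigl\{w:\ \|w-\Pi w\|\leq\|\Pi w\|\bigr\}.$$

\begin{lem}\label{lemcone}
{\sl Let $\cS$ be a bounded operator, and let $\Pi$ be a projection of finite rank which commutes with $\cS$. Assume that, for some $\rho\geq1$,
\begin{equation}\label{dich}
\|\cS w\|\geq8\rho\|w\|\ \hbox{ on }{\rm Ran}\,\Pi,\andf\|\cS w\|\leq\rho\|w\|\ \hbox{ on }\ker\Pi.
\end{equation}
Let $\Pi_n$ and $\Pi_n'$ be projections which converge to $\Pi$ in norm. Let $w_n\in\cC(\Pi_n)$ with $\|\Pi_nw_n\|=1$, and let $w_n'$ be such that
\begin{equation}\label{hyp}
w_n\rightharpoonup w,\qquad w_n'\rightharpoonup\cS w,\qquad
\limsup_{n\to\infty}\bigl(\|w_n'\|^2-\|w_n\|^2\bigr)\leq\|\cS w\|^2-\|w\|^2.
\end{equation}
Then $w_n'\in\cC(\Pi_n')$ and $\|\Pi_n'w_n'\|\geq4\rho$ for all large $n$.}
\end{lem}

\begin{proof}
As $\Pi$ has finite rank, $\Pi_nw_n\to\Pi w$ and $\Pi_n'w_n'\to\cS\Pi w$ strongly. Hence $\|\Pi w\|=1$, $\|w-\Pi w\|\leq1$, and $\lim\|\Pi_n'w_n'\|\geq8\rho$. Since $\|w_n\|\leq2$, the assumption \eqref{hyp} gives
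$$\limsup\|w_n'-\cS w\|^2=\limsup\|w_n'\|^2-\|\cS w\|^2\leq4.$$
Therefore $\limsup\|w_n'-\Pi_n'w_n'\|\leq2+\|\cS(w-\Pi w)\|\leq3\rho$.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{propgrowth}}]
We fix $m$, $N$ and $\gamma$ as in Proposition \ref{propgap}, work in $X_m$, and drop the index $m$ from the operators. Let $\Pi(t)$ be the Riesz projection of $\cB(t)$ associated with $\{\Re\lambda>\gamma\}$. It is nonzero, of finite rank, and norm continuous in $t$.

The union of the spectra of $\cB(t)$ over $t\in[1,\ell]$ is compact and misses the line $\Re\lambda=\gamma$. So it misses a strip $|\Re\lambda-\gamma|\leq\delta$ with $\delta>0$. Dunford's formula on two fixed rectangles then gives, for $s\geq0$,
$$\bigl\|e^{s\cB(t)}(1-\Pi(t))\bigr\|\leq C_2e^{(\gamma-\delta)s}\andf
\bigl\|e^{-s\cB(t)}\Pi(t)\bigr\|\leq C_2e^{-(\gamma+\delta)s},$$
with $C_2$ independent of $t\in[1,\ell]$. We fix $s_0>0$ with $e^{\delta s_0}\geq8C_2$. Then $\cS=e^{s_0\cB(t)}$ and $\Pi=\Pi(t)$ satisfy \eqref{dich} with $\rho\eqdef e^{\gamma s_0}$.

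We claim that for all sufficiently large $a$, all $t>0$, and all solutions $v$ of \eqref{linm} on $[t,t']$, where $t'\eqdef te^{s_0/a}$,
\begin{equation}\label{claim1}
v(t)\in\cC(\Pi(t))\ \Longrightarrow\ v(t')\in\cC(\Pi(t'))\ \hbox{ and }\ \|\Pi(t')v(t')\|\geq4\rho\,\|\Pi(t)v(t)\|.
\end{equation}
By \eqref{conj}, it suffices to consider $t\in[1,\ell]$. If the claim is false, there are counterexamples $(a_n,t_n,v_n)$ with
$$a_n\to\infty,\qquad t_n\to t_*,\qquad\|\Pi(t_n)v_n(t_n)\|=1,\qquad v_n(t_n)\rightharpoonup w.$$
For $s\in[0,s_0]$, let $\tau_n(s)\eqdef t_ne^{s/a_n}$ and $z_n(s)\eqdef v_n(\tau_n(s))$. Then
\begin{equation}\label{fast}
\pa_sz_n+\f{\tau_n}{a_n}\Lambda^\beta z_n=\cB(\tau_n)z_n,
\end{equation}
and
\begin{equation}\label{fasten}
\|z_n(s)\|^2\leq\|z_n(0)\|^2+2\Re\int_0^s\langle\cK(\tau_n)z_n,z_n\rangle\,ds'.
\end{equation}
In particular, $z_n$ is bounded. Moreover, $\cB(\tau_n(s))\to\cB(t_*)$ and $\cK(\tau_n(s))\to\cK(t_*)$ in norm, uniformly in $s$.

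For $\varphi\in X_m\cap H^2$, the equation \eqref{fast} shows that the functions $\langle z_n(s),\varphi\rangle$ are uniformly Lipschitz. So, along a subsequence, $z_n(s)\rightharpoonup z(s)$ for every $s$. Passing to the limit in \eqref{fast} tested against $\varphi$, we find $z(s)=e^{s\cB(t_*)}w$. Since $\cK(t_*)$ is compact, dominated convergence gives
$$2\Re\int_0^{s_0}\langle\cK(\tau_n)z_n,z_n\rangle\,ds\longrightarrow
2\Re\int_0^{s_0}\langle\cK(t_*)z,z\rangle\,ds=\|z(s_0)\|^2-\|w\|^2.$$
In view of \eqref{fasten}, the sequences $w_n=z_n(0)$ and $w_n'=z_n(s_0)$ satisfy \eqref{hyp} with $\cS=e^{s_0\cB(t_*)}$. Lemma \ref{lemcone}, applied with $\Pi_n=\Pi(t_n)$ and $\Pi_n'=\Pi(\tau_n(s_0))$, contradicts the choice of $v_n$. This proves \eqref{claim1}.

Now we take a unit vector $v(1)\in{\rm Ran}\,\Pi(1)$ and iterate \eqref{claim1}. We obtain
$$\|S(t,1)\|\geq\rho^k=t^{a\gamma}\quad\hbox{for }t=e^{ks_0/a},\ k\geq1.$$
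On the other hand, \eqref{power} gives $\|S(t,1)\|\leq\ell^{Ca}\|\cM^j\|$ for $\ell^j\leq t<\ell^{j+1}$. Hence $\|\cM^j\|\geq\ell^{-Ca}\ell^{ja\gamma}$ for infinitely many $j$, and ${\rm spr}(\cM)\geq\ell^{a\gamma}$.
\end{proof}

\section{The proof of Proposition \ref{propnonlin}}\label{secnonlin}

In this section $N$, $a$, $\chi$ and $\kappa$ are fixed, and we work in the whole space $X$.

We use the following classical fact. For $t_0>0$ and real $v(t_0)\in X\cap H^\infty$, the equation \eqref{eqv} has a unique global solution in $C([t_0,\infty[;H^\infty)$, which depends continuously on $v(t_0)$ in $L^2$. When $\chi$ is a cut-off, $\bar u+v$ is an $H^\infty$ solution of \eqref{NSb}, and global existence follows from the maximum principle for the vorticity \cite{CC} and the Beale-Kato-Majda criterion \cite{MB}. When $\beta=2$ and $\chi\equiv1$, it follows from the usual 2-D energy estimates, since $\bar u$ and all its derivatives are bounded for $t\geq t_0$.

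Let $v$ solve \eqref{eqv}, let $\varrho$ be a negative integer power of $\mu$, and let $\alpha>0$. Then
\begin{equation}\label{resc}
z(t,x)\eqdef\alpha^{-1}\varrho\,v(\varrho^\beta t,\varrho x)
\end{equation}
solves
\begin{equation}\label{eqz}
\pa_tz+\Lambda^\beta z+a\,\PP\bigl(\Omega^\varrho x^\perp\cdot\nabla z+z\cdot\nabla(\Omega^\varrho x^\perp)\bigr)+\e\,\PP(z\cdot\nabla z)=0,
\end{equation}
where $\e=\alpha\varrho^{\beta-2}$ and $\Omega^\varrho(t,r)\eqdef\varrho^\beta\Omega_\chi(\varrho^\beta t,\varrho r)$. By \eqref{DSS} and \eqref{trunc},
\begin{equation}\label{closeOm}
\|\Omega^\varrho(t)-\Omega(t)\|_{L^\infty}+\|r\pa_r(\Omega^\varrho-\Omega)(t)\|_{L^\infty}\leq C\varrho^\beta.
\end{equation}

We shall need two lemmas, whose proofs are postponed to the end of the section.

\begin{lem}\label{lemcomp}
{\sl Let $L>1$. Let $z_n$ be solutions of \eqref{lin} on $[1,L]$, or real $H^\infty$ solutions of \eqref{eqz} on $[1,L]$ with parameters $\varrho_n\to0$ and $\e_n\to0$. If $z_n(1)\rightharpoonup w$ in $X$, then $z_n(L)\rightharpoonup S(L,1)w$ and
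$$\limsup_{n\to\infty}\bigl(\|z_n(L)\|^2-\|z_n(1)\|^2\bigr)\leq\|S(L,1)w\|^2-\|w\|^2.$$}
\end{lem}

\begin{lem}\label{lemreg}
{\sl Let $v$ be a real $H^\infty$ solution of \eqref{eqv}, and set
$$E_k(t)\eqdef\sum_{j=0}^kt^{\f{2j}\beta}\|\nabla^jv(t)\|_{L^2}^2.$$
Then $t\|\nabla v(t)\|_{L^\infty}\leq Ct^{1-\f2\beta}E_3(t)^{\f12}$. Moreover, for each $k\geq1$,
$$tE_k'(t)\leq C_k\|v(t)\|^2\quad\hbox{whenever}\quad t\|\nabla v(t)\|_{L^\infty}\leq1.$$}
\end{lem}

\begin{proof}[{\bf Proof of Proposition \ref{propnonlin}}] We divide the proof into five parts.

\smallskip
\noindent$\bullet$ {\bf The dichotomy for $\cM$.}
By Lemma \ref{lemcomp}, $\limsup\|\cM w_n\|\leq\limsup\|w_n\|$ whenever $w_n\rightharpoonup0$. So if $P_n$ is the orthogonal projection onto the first $n$ vectors of a Hilbert basis of $X$, then $\limsup\|\cM(1-P_n)\|\leq1$. Thus the essential spectral radius of $\cM$ is at most $1$, and its spectrum outside the closed unit disc consists of isolated eigenvalues of finite multiplicity.

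We choose $\rho_0\in\,]\ell^\kappa,{\rm spr}(\cM)[$ such that the circle of radius $\rho_0$ does not meet the spectrum. Let $\Pi$ be the Riesz projection associated with the exterior of this circle. It is nonzero, has finite rank, and commutes with complex conjugation. For a large integer $k_0$, the condition \eqref{dich} holds with $\cS\eqdef\cM^{k_0}$ and $\rho\eqdef\rho_0^{k_0}$. We set
$$L\eqdef\ell^{k_0},\qquad\cD_*\eqdef\cD^{k_0},\qquad t_j\eqdef L^{-j},$$
so that $\cS=\cD_*S(L,1)$ and $\rho>L^\kappa$.

\smallskip
\noindent$\bullet$ {\bf The invariant cone for the nonlinear equation.}
For a real $H^\infty$ solution $v$ of \eqref{eqv}, we write $w_j\eqdef\cD_*^{-j}v(t_j)$. We claim that there exists $J$ such that, for all $j>J$ and all such solutions on $[t_j,t_{j-1}]$,
\begin{equation}\label{claim2}
w_j\in\cC(\Pi),\ \ \|\Pi w_j\|\leq t_j^\kappa\ \Longrightarrow\ w_{j-1}\in\cC(\Pi),\ \ \|\Pi w_{j-1}\|\geq4\rho\,\|\Pi w_j\|.
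\end{equation}
Otherwise there are counterexamples along a sequence $j\to\infty$. They satisfy $\Pi w_j\neq0$, because $\Pi w_j=0$ would force $v=0$. We rescale them by \eqref{resc} with $\varrho=t_j^{1/\beta}$ and $\alpha=\|\Pi w_j\|$. This gives solutions $z$ of \eqref{eqz} on $[1,L]$ with
$$z(1)=\alpha^{-1}w_j,\qquad\cD_*z(L)=\alpha^{-1}w_{j-1},\qquad\e\leq t_j^{\kappa+1-\f2\beta}\to0.$$
Since $\|z(1)\|\leq2$, we may assume that $z(1)$ converges weakly. By Lemma \ref{lemcomp}, the sequences $z(1)$ and $\cD_*z(L)$ satisfy \eqref{hyp}. Lemma \ref{lemcone} then gives a contradiction. This proves \eqref{claim2}, which remains true if $J$ is increased.

\smallskip
\noindent$\bullet$ {\bf The approximating solutions.}
The cone $\cC(\Pi)$ contains a neighborhood of each nonzero real vector of ${\rm Ran}\,\Pi$. So we can fix a real field $\varphi\in\cC(\Pi)\cap H^\infty$ with $\|\Pi\varphi\|=1$. For $n>J$ and $\eta\geq0$, we consider the solution of \eqref{eqv} on $[t_n,\infty[$ with $w_n=\eta\varphi$, and we set
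$$\Phi_n(\eta)\eqdef\max_{J\leq j\leq n}t_j^{-\kappa}\|\Pi w_j\|.$$
This function is continuous, with $\Phi_n(0)=0$ and $\Phi_n(t_n^\kappa)\geq1$. We choose $\eta_n\in\,]0,t_n^\kappa]$ with $\Phi_n(\eta_n)=1$, and call $v_n$ the corresponding solution.

We apply \eqref{claim2} to $v_n$ successively for $j=n,n-1,\dots,J+1$. All the $w_j$ with $J\leq j\leq n$ belong to $\cC(\Pi)$, so $\|v_n(t_j)\|\leq2t_j^\kappa$. Since $4\rho>L^\kappa$, the numbers $t_j^{-\kappa}\|\Pi w_j\|$ increase as $j$ decreases. The maximum is therefore attained at $j=J$:
\begin{equation}\label{nonzero}
\|\Pi\,\cD_*^{-J}v_n(t_J)\|=t_J^\kappa.
\end{equation}
By \eqref{derubar} and the energy identity, $\f d{dt}\|v_n\|^2\leq Ct^{-1}\|v_n\|^2$. Hence
\begin{equation}\label{L2bound}
\|v_n(t)\|\leq Ct^\kappa\quad\hbox{for }t_n\leq t\leq t_J,
\end{equation}
with $C$ independent of $n$ and $J$.

At the starting time, $E_k(t_n)\leq C_k\eta_n^2\|\varphi\|_{H^k}^2\leq C_kt_n^{2\kappa}$. As long as $t\leq t_J$ and $t\|\nabla v_n\|_{L^\infty}\leq1$, Lemma \ref{lemreg} and \eqref{L2bound} give
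\begin{equation}\label{Hkbound}
E_k(t)\leq C_kt^{2\kappa}\andf t\|\nabla v_n(t)\|_{L^\infty}\leq Ct^{\kappa+1-\f2\beta},
\end{equation}
again with constants independent of $n$ and $J$. We fix $J$ so large that $Ct_J^{\kappa+1-2/\beta}\leq\f12$. By continuity, \eqref{Hkbound} then holds on the whole interval $[t_n,t_J]$.

\smallskip
\noindent$\bullet$ {\bf The passage to the limit.}
By \eqref{Hkbound} and the equation, $v_n$ and $\pa_tv_n$ are bounded in every $H^k$ on compact subsets of $]0,t_J]$. A subsequence therefore converges locally uniformly with all its space derivatives, and weakly in $H^k$ at each time. The limit $v$ solves \eqref{eqv} on $]0,t_J]$ and satisfies \eqref{Hkbound}. As $\Pi$ has finite rank, \eqref{nonzero} passes to the limit, so $v(t_J)\neq0$. Continuing $v$ beyond $t_J$, we obtain a nonzero global solution which satisfies \eqref{vestb}.

\smallskip
\noindent$\bullet$ {\bf A continuum of solutions.}
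The equation \eqref{eqv} is invariant under rotations about the origin. Suppose that $v$ were invariant under all of them. Being divergence-free and smooth, it would have $v^r=0$. By \eqref{energy}, $\|v(t)\|$ would then be nonincreasing, and \eqref{vestb} would give $v=0$. So the rotations which fix $v$ form a proper closed subgroup of the circle, that is, a finite group. Rotating $v$ thus gives a continuum of distinct solutions.
\end{proof}

We now prove the two lemmas.

\begin{proof}[{\bf Proof of Lemma \ref{lemcomp}}]
In both cases $z_n$ satisfies \eqref{energy}, with $\Omega^{\varrho_n}$ in place of $\Omega$ in the second case. By \eqref{closeOm} and Gronwall's inequality, $z_n$ is bounded in $L^\infty(1,L;X)\cap L^2(1,L;H^{\beta/2})$.

For each divergence-free $\varphi\in C_c^\infty$, the equation shows that the functions $\langle z_n(t),\varphi\rangle$ are uniformly Lipschitz. So every subsequence has a further subsequence along which $z_n(t)\rightharpoonup z(t)$ for all $t\in[1,L]$. By \eqref{closeOm} and \eqref{ident}, the field $\Omega^{\varrho_n}x^\perp$ and its gradient converge locally uniformly. The nonlinear term tested against $\varphi$ is $O(\e_n)$. Hence $z$ is a weakly continuous weak solution of \eqref{lin} with $z(1)=w$. It follows that $z(t)=S(t,1)w$, and that the whole sequence converges.

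Next, let $\zeta_\delta$ be a standard mollifier in $x$. Then $z_n*\zeta_\delta\to z*\zeta_\delta$ pointwise and boundedly, while
$$\|z_n-z_n*\zeta_\delta\|_{L^2(1,L;L^2)}\leq C\delta^{\f\beta2}.$$
So $z_n\to z$ strongly in $L^2(1,L;L^2_{\rm loc})$. By Lemma \ref{lemOm} (ii), $r\pa_r\Omega$ tends to zero at infinity, uniformly for $t\in[1,L]$. Together with \eqref{closeOm}, this shows that the last term of \eqref{energy} for $z_n$ converges to the same term for $z$. The dissipation term is weakly lower semicontinuous. Comparing \eqref{energy} for $z_n$ and for $z$ gives the stated inequality.
\end{proof}

\begin{proof}[{\bf Proof of Lemma \ref{lemreg}}]
The two assertions and the bounds \eqref{derubar} are invariant under the scaling $u\mapsto\varrho^{\beta-1}u(\varrho^\beta t,\varrho x)$, applied to both $\bar u$ and $v$, for any $\varrho>0$. So it suffices to prove them at $t=1$, with constants which depend only on those in \eqref{derubar}.

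The first assertion is then the embedding of $H^3(\R^2)$ into $W^{1,\infty}$. For the second one, we apply $\nabla^j$ to \eqref{eqv} for $j\leq k$ and take the inner product with $\nabla^jv$. The term $(\bar u+v)\cdot\nabla\nabla^jv$ does not contribute. In all the remaining terms, $\bar u$ is differentiated at least once. Using \eqref{derubar} and the standard commutator estimate for $v\cdot\nabla v$ (see \cite{MB}), we get at $t=1$
$$E_k'+2\|\Lambda^{k+\f\beta2}v\|^2\leq C_k\bigl(1+\|\nabla v\|_{L^\infty}\bigr)E_k\leq2C_kE_k.$$
By Plancherel's identity, $2C_kE_k\leq\|\Lambda^{k+\f\beta2}v\|^2+C_k'\|v\|^2$. The lemma follows.
\end{proof}

\section{The proofs of Theorem \ref{thm2} and Corollary \ref{cor1}}\label{secthm2}

\begin{proof}[{\bf Proof of Theorem \ref{thm2}}]
We fix $\kappa>2/\beta$ and $N\geq N_0$, and we take $a>\kappa/\gamma$ so large that Proposition \ref{propgrowth} applies. Proposition \ref{propnonlin} gives a continuum of solutions $u=\bar u+v$ of \eqref{NSb} for $t>0$.

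Since $\beta<2$, the datum \eqref{datab} belongs to $L^2$. Hence
$$\bar u\in C([0,\infty[;L^2)\cap C(]0,\infty[;H^\infty).$$
By \eqref{vestb}, $u$ belongs to the same space and $u(0)=u_{\rm in}$. The identity \eqref{eneq} holds for $s>0$ because $u$ is smooth, and it extends to $s=0$ by continuity and monotone convergence. In the same way, the weak formulation holds up to $t=0$. So each $u$ is a Leray-Hopf solution.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor1}}]
We apply Theorem \ref{thm1} with a cut-off and $\kappa=2$. Let $u=\bar u+v$ be one of the solutions with $v\not\equiv0$. Since $v$ is continuous in $L^2$, there are $t_0,\delta>0$ such that $\|v(t_0+s)\|\geq\delta$ for all small $s>0$. We set
$$u_1(t)\eqdef\bar u(t+s)\andf u_2(t)\eqdef u(t+s).$$
The part of $u_{\rm in}$ in $\{r<\sqrt s\}$ has $L^1$ norm at most $C\sqrt s$. The remaining part has $L^2$ norm at most $C|\log s|^{1/2}$. The $L^1$--$L^2$ estimate for the heat flow and \eqref{vest} then give
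$$\|u_1(0)\|_{L^2}+\|u_2(0)\|_{L^2}\leq C_3|\log s|^{\f12}\andf\|u_1(0)-u_2(0)\|_{L^2}\leq Cs^2\leq s$$
for small $s$. It remains to take $s=\exp(-E^2/C_3^2)$.
\end{proof}

\appendix

\section{The proof of Lemma \ref{lemOm}}\label{appA}

Let $G\eqdef G_1$, so that $G_t(Y)=t^{-4/\beta}G(t^{-1/\beta}Y)$ for $Y\in\R^4$. The function $G$ is smooth and positive, its Fourier transform is $e^{-|\xi|^\beta}$, and
\begin{equation}\label{kernel}
|\nabla^kG(Y)|\leq C_k(1+|Y|)^{-4-\beta-k},\qquad k\geq0.
\end{equation}
For $k=0$ this bound is in \cite{BG}, in every dimension. The case $k\geq1$ follows, because $r^{-1}\pa_r$ maps the kernel in dimension $d$ to a constant multiple of the kernel in dimension $d+2$.

\begin{proof}[{\bf Proof of Lemma \ref{lemOm}}]
(i) Let $z\eqdef-\beta+iN$. For $r=Nt^{1/\beta}e^\sigma$, we set $\e\eqdef t^{1/\beta}/r=e^{-\sigma}/N$. Let $e_1$ be the first basis vector of $\R^4$. A change of variables in \eqref{defOm} gives
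$$W_{N,t}(\sigma)=\Re\Bigl(e^{i(N\sigma+\phi_{N,t})}e^{-\beta\sigma}F_N(\sigma)\Bigr)\with
F_N(\sigma)\eqdef\int_{\R^4}G(Y)\,|e_1-\e Y|^z\,dY.$$
So we have to show that $e^{-\beta\sigma}F_N\to A$ uniformly on $\R$.

Let $\sigma_0>0$, and consider first $\sigma\geq-\sigma_0$. Then $N\e\leq e^{\sigma_0}$, and
$$F_N(\sigma)-\exp\bigl(-e^{-\beta\sigma}\bigr)=\int_{\R^4}G(Y)\bigl(|e_1-\e Y|^z-e^{-iN\e Y_1}\bigr)\,dY.$$
On a fixed ball $|Y|\leq K$, we have $z\log|e_1-\e Y|=-iN\e Y_1+O(1/N)$, so this part of the integral tends to zero uniformly in $\sigma$. Outside the ball, we treat separately the set where $|e_1-\e Y|<\f12$, on which $|Y|>1/(2\e)$. By \eqref{kernel},
$$\int_{|Y|>K}G(Y)\bigl(1+|e_1-\e Y|^{-\beta}\bigr)\,dY\leq C\bigl(K^{-\beta}+\e^\beta\bigr).$$
Letting $N\to\infty$ and then $K\to\infty$, we obtain uniform convergence for $\sigma\geq-\sigma_0$.

For $\sigma\leq0$, we use the identity, valid in the sense of distributions on $\R^4$,
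$$\Delta_Y^2|e_1-\e Y|^{z+4}=\e^4(z+2)(z+4)^2(z+6)\,|e_1-\e Y|^z.$$
We integrate by parts four times. By \eqref{kernel}, the boundary terms on $|Y|=K$ are $O(K^{-\beta})$ as $K\to\infty$. Each of the four factors containing $z$ has modulus at least $N$. Hence
$$|F_N(\sigma)|\leq(N\e)^{-4}\int_{\R^4}|\Delta^2G(Y)|\,(1+\e|Y|)^{4-\beta}\,dY\leq C(N\e)^{-4}\bigl(1+\e^{4-\beta}\bigr).$$
Since $N\e=e^{-\sigma}$ and $\beta\leq2$, this yields
$$e^{-\beta\sigma}|F_N(\sigma)|\leq C\bigl(e^{2\sigma}+N^{-2}\bigr)\quad\hbox{for }\sigma\leq0.$$
As $A(\sigma)\to0$ for $\sigma\to-\infty$ and $\sigma_0$ is arbitrary, \eqref{profile} follows.

\smallskip
(ii) For a radial function $f$ with $|f|+|r\pa_rf|\leq Cr^{-\beta}$, an integration by parts gives
\begin{equation}\label{commut}
r\pa_r(G_t*f)=G_t*(r\pa_rf)+\dive(YG_t)*f.
\end{equation}
By \eqref{kernel}, the functions $G_t$ and $\dive(YG_t)$ belong to $L^1\cap L^\infty$, and their $L^1$ norms do not depend on $t$. For $f=r^{-\beta}\cos(N\log r)$, both $f$ and $r\pa_rf$ belong to $L^{3/2}+L^q$ for some finite $q$. So $\Omega(t)$ and $r\pa_r\Omega(t)$ belong to $C_0$. They are continuous in $t$ because dilations are continuous in the dual Lebesgue spaces. Smoothness follows from \eqref{kernel}.

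\smallskip
(iii) For $f=(1-\chi)r^{-\beta}\cos(N\log r)$, the functions $f$ and $r\pa_rf$ are bounded. So \eqref{trunc} follows from \eqref{commut}.

Finally, let $\widetilde G_t$ be the kernel of $e^{-t\Lambda^\beta}$ in $\R^2$. By scaling and the two-dimensional version of \eqref{kernel},
$$\bigl\||\nabla^k\widetilde G_t|*|x|^{-\nu}\bigr\|_{L^\infty}\leq Ct^{-\f{k+\nu}\beta}\quad\hbox{for }k\geq0,\ 0<\nu<2.$$
If $\beta=2$, we use this with $k=j$ and $\nu=1$, since $|u_{\rm in}|\leq a/r$. If $\beta<2$, we use it with $k=j-1$ and $\nu=\beta$, since $|\nabla u_{\rm in}|\leq Cr^{-\beta}$. In both cases we obtain \eqref{derubar}. The field $\bar u(t)$ is bounded because $u_{\rm in}\in L^1+L^\infty$.
\end{proof}

\end{document}
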